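\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\rank}{rank}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}_2}
\def\A{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}

\title[The thick-thin conjecture and tameness]{The thick-thin conjecture and tameness of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the thick-thin conjecture of Avramidi and Nguyen-Phan: every complete, finite volume manifold of bounded nonpositive curvature contains a compact set that cannot be homotoped off itself. We also show that such a manifold is tame if and only if its fundamental group is of type $FP$ over $\F$, and if and only if it has no arbitrarily short closed geodesics. Both results come from a vanishing theorem for complexes of commuting elements in fundamental groups of aspherical manifolds.
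\end{abstract}
\maketitle

\section{Introduction}
This paper answers two questions about a noncompact, nonpositively curved manifold: whether it can be pushed out to infinity, and when it can be pulled back into a compact set. Throughout, $M$ is a connected, complete, noncompact Riemannian $n$-manifold of finite volume with $-1\leq\sec\leq0$.

For locally symmetric $M$, Pettet and Souto \cite{PS} showed that periodic maximal flats cannot be homotoped into the end. Farb conjectured that a tame\footnote{That is, homeomorphic to the interior of a compact manifold with boundary.} $M$ of geometric rank one contains a loop with this property. Avramidi and Nguyen-Phan \cite{ANex} disproved this. They conjectured instead that every tame $M$ has a compact subset that cannot be homotoped out of all compact sets. We prove their conjecture, and we do not need tameness.

\begin{theorem}\label{main}
There is a compact set $C\subset M$ whose inclusion is not homotopic to a map into $M\setminus C$. In particular, for all small $\varepsilon>0$ the $\varepsilon$-thick part of $M$ cannot be homotoped into the $\varepsilon$-thin part.
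\end{theorem}

The lower curvature bound is necessary, since the product of a closed hyperbolic surface with $\R$ has a complete, finite volume metric of negative curvature \cite{NP}.

Short closed geodesics are a serious difficulty. If $M$ has no arbitrarily short closed geodesics, then it is tame by a theorem of Gromov and Schroeder (\cite{Gneg,BGS}; see also \cite[Section 1]{ANhalf}). On the other hand, Gromov \cite{Gneg} built finite volume graph manifolds of infinite topological type in which shorter and shorter closed geodesics exit the end. Our second theorem says that such geodesics always force infinite topology.

\begin{theorem}\label{tame}
The following are equivalent.
\begin{enumerate}
\item $M$ is tame.
\item $\pi_1M$ is of type $FP$ over $\F$.\footnote{That is, the trivial module $\F$ has a finite resolution by finitely generated projective modules. This holds, for instance, if $M$ is homotopy equivalent to a finite complex.}
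\item The lengths of the closed geodesics of $M$ are bounded away from zero.
\end{enumerate}
\end{theorem}

So the Gromov--Schroeder theorem has a converse, and tameness of $M$ depends only on $\pi_1M$. The description of ends in \cite{ANhalf}, which assumes (3), therefore applies to every tame $M$.

\bigskip
\noindent\textbf{The method} is homological. For a space $Y$, let $K(Y)$ be the mapping cone of the augmentation $C_*(Y;\F)\to\F$, so that $H_{i+1}(K(Y))=\overline H_i(Y;\F)$. For a subset $\A$ of a group, let $\Delta(\A)$ be the simplicial complex whose simplices are the finite sets of commuting elements of $\A$.

\begin{definition}
A group $\Gamma$ is \emph{integral} if, whenever $t\in\Gamma$ commensurates a finitely generated abelian subgroup $A$, the eigenvalues of $t$ on $A\otimes\Q$ are algebraic integers. A set $\A\subset\Gamma\setminus\{1\}$ is \emph{admissible} if it is closed under conjugation and nonzero powers, and contains every nontrivial commutator $[u,v]$ that commutes with both $u$ and $v$.
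\end{definition}

\begin{theorem}\label{vanish}
Let $\Gamma$ be the fundamental group of an aspherical $n$-manifold, not necessarily compact. Suppose $\Gamma$ is integral and $\A\subset\Gamma$ is admissible, and let $K=K(\Delta(\A))$. Then for every subgroup $S\leq\Gamma$,
$$H_j(S;K)=H_j(S;K\otimes K)=0\quad\text{for }j>n.$$
\end{theorem}

\begin{remark}
Taking $S=1$ gives $\overline H_i(\Delta(\A);\F)=0$ for $i\geq\lfloor n/2\rfloor$. This is a homological counterpart of the half dimensional collapse of \cite{ANhalf} that makes no reference to a metric. A related mod $2$ bound for right-angled Artin groups is in \cite{ADOS}.
\end{remark}

For a suitable $\A$, the thin part of the universal cover of $M$ maps to $\Delta(\A)$, and this produces a nonzero class in $H^0_c(M;K)$. Theorem \ref{vanish} and Smith theory force its square to be nonzero. The support of a class with nonzero square cannot be homotoped off itself.

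To prove Theorem \ref{vanish} we write $K=W(\F)$ for an operation $W$ on complexes of modules that is self-adjoint for the pairing $H_*(\Gamma;-\otimes-)$. Repeatedly intersecting a class of degree greater than $n$ with itself would make the iterates of $W$ produce homology in arbitrarily high degrees. The main step is to show that they do not.

The use of commensurability classes of abelian subgroups, and of centers of nilpotent groups to map the thin part to them, comes from \cite{ANhalf}. Our squaring lemma is classical Smith--Steenrod theory. Mod $2$ squares with twisted coefficients also appear in recent work on the Singer and Charney--Davis conjectures; see \cite{links}, and also \cite{singer}.

\bigskip
\noindent\textbf{An example.} Gromov's graph manifolds are infinite unions of pieces $\Sigma_i\times S^1$ whose fibers get shorter and shorter. Their ends are thin because of hyperbolic isometries, so there are no horoballs to push along. However, the boundary of each piece is filled by the short fibers of its neighbors. Proposition \ref{key} below says that a compact set enclosed in this way, or by cusps, or by a mixture of the two, cannot be homotoped off itself. We apply it to a large compact set to get Theorem \ref{main}, and to a piece far out in the end to get Theorem \ref{tame}.

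\section{Preliminaries}
Homology is taken over $\F$, and tensor products are over $\F$ with the diagonal action. Except in Section \ref{algebra}, $\Gamma=\pi_1M$ and $X$ is the universal cover of $M$.

\subsection{Isometries}
For an isometry $\gamma$, put $d_\gamma(x)=d(x,\gamma x)$, $|\gamma|=\inf d_\gamma$ and $\Min(\gamma)=\{d_\gamma=|\gamma|\}$. The isometry is \emph{semisimple} if $\Min(\gamma)\neq\emptyset$ and \emph{parabolic} otherwise. Its nonzero powers have the same type. Nontrivial semisimple elements of $\Gamma$ are \emph{hyperbolic}. We use three facts, of which the first two are standard \cite{BGS,BH}.
\begin{itemize}
\item[(P1)] The function $d_\gamma$ is convex. It is not increased by a $1$-Lipschitz map commuting with $\gamma$, such as the nearest point projection to a $\gamma$-invariant closed convex set.
\item[(P2)] If $a_1,\dots,a_r$ are commuting semisimple isometries, then $\bigcap\Min(a_i)$ is nonempty and lies in $\Min(a)$ for every $a\in\langle a_1,\dots,a_r\rangle$.
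\item[(P3)] Let $a$ be semisimple, and let $P\subset\Min(a^j)$ be closed, convex and $a$-invariant, where $j\geq1$. If $\dim(P\cap\Min(a))=\dim P$, then $P\subset\Min(a)$.
\end{itemize}
For (P3), the axes of $a^j$ split $P$ as $\R\times P'$. (Omit the factor $\R$ if $a$ has a fixed point.) The isometry that $a$ induces on $P'$ fixes an open set, so it is trivial because geodesics do not branch. All three facts hold in any proper CAT(0) space that is also a finite dimensional Alexandrov space with curvature bounded below.

Call a hyperbolic $\gamma\in\Gamma$ \emph{wide} if $\Min(\gamma)$ has nonempty interior. By (P3), a wide $\gamma$ has $\Min(\gamma^j)=\Min(\gamma)$ for all $j\neq0$.

We also use barycenters of finitely supported probability measures on $X$. They lie in the closed convex hull of the support and are $1$-Lipschitz for the Wasserstein distance \cite{Sturm}.

\subsection{The Margulis lemma}
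There are $\mu\in(0,1]$ and $m\geq1$, depending only on $n$, such that for every $x\in X$ the group $\langle\gamma\in\Gamma:d_\gamma(x)\leq\mu\rangle$ has a normal nilpotent subgroup of index dividing $m$ \cite{BGS}. So
$$N(x)=\langle\gamma^m:\gamma\in\Gamma,\ d_\gamma(x)\leq\mu\rangle$$
is finitely generated and nilpotent, of class at most $n$.

\begin{lemma}\label{nil}
If $N\leq\Gamma$ is finitely generated and nilpotent, then the nontrivial elements of $[N,N]$ are parabolic and the hyperbolic elements of $N$ are central.
\end{lemma}
\begin{proof}
A nontrivial element of $[N,N]$ is distorted, so it has translation length zero. It has no fixed point, so it is parabolic. Suppose $a\in N$ is hyperbolic and not central. Choose $g$ not commuting with $a$, as low as possible in the upper central series. Then $c=gag^{-1}a^{-1}\neq1$ commutes with $a$, and hence so does $gag^{-1}$. By (P2), $c$ is semisimple, a contradiction.
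\end{proof}

\subsection{Covering the end}
Let $\ell(x)$ be the minimum of $d_\gamma(x)$ over $\gamma\neq1$, and let $p(x)$ be the minimum over parabolic $\gamma$, with $p=\infty$ if there are none. Both functions descend to $M$. Since the volume is finite, $\ell\to0$ at infinity in $M$.

\begin{lemma}\label{cover}
For each $\delta>0$ there is a compact set $Q_\delta\subset M$ such that every $x\in X$ lying over $M\setminus Q_\delta$ either has $p(x)\leq\delta$ or lies in $\Min(\gamma)$ for a wide $\gamma$ with $|\gamma|\leq\delta$.
\end{lemma}
\begin{proof}
For $r\leq\mu$, let $P_r(x)$ be the intersection of the sets $\Min(\gamma^m)$ over hyperbolic $\gamma$ with $d_\gamma(x)\leq r$. By Lemma \ref{nil} and (P2), it is nonempty and $N(x)$-invariant. Let $f(x)$ be the barycenter of the projections of $x$ to the $P_r(x)$, with $r$ uniformly distributed in $[\mu/2,\mu]$. For $x'$ near $x$ we have $P_r(x')=P_r(x)$ outside a set of $r$ of small measure. So $f$ is a continuous equivariant map.

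By (P1), elements of $N(x)$ move the points of the segment $[x,f(x)]$ no more than they move $x$. Thus $\ell\leq m\ell(x)$ on this segment whenever $\ell(x)\leq\mu$. It follows that $f$ descends to a map $M\to M$ that is properly homotopic to the identity, and therefore onto.

Let $Q_\delta$ be the image under $f$ of the compact set $\{\ell\geq\min(\delta/m,\mu/2)\}\subset M$. A point over $M\setminus Q_\delta$ is of the form $f(x)$, where some $\gamma\neq1$ has $d_\gamma(x)<\min(\delta/m,\mu/2)$. If $\gamma$ is parabolic then $p(f(x))\leq\delta$. Otherwise $f(x)\in\Min(\gamma^m)$. So the open set over $M\setminus Q_\delta$ is covered by $\{p\leq\delta\}$ and the sets $\Min(a)$ with $0<|a|\leq\delta$. This is a locally finite closed cover, so its members with empty interior can be discarded.
\end{proof}

\subsection{Pushing}\label{push}
Let $G\leq\Gamma$. Let $\A\subset G\setminus\{1\}$ be invariant under conjugation in $G$ and contain all parabolic elements of $G$, and write $\Delta=\Delta(\A)$. We construct two continuous $G$-equivariant maps.

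\medskip
\noindent\textbf{The map $\tau$.} Fix $0<\varepsilon\leq\mu$, and put $S_r(x)=\A\cap\{\gamma^m:\gamma\in\Gamma,\ d_\gamma(x)<r\}$. Suppose $S_{\varepsilon/2}(x)\neq\emptyset$. For $r\in[\varepsilon/2,\varepsilon]$, let $z_r(x)$ be the set of nontrivial iterated commutators of greatest possible weight in the elements of $S_r(x)$.\footnote{If these elements commute, then $z_r(x)=S_r(x)$.} It is central in $\langle S_r(x)\rangle$, and it lies in $\A$ by Lemma \ref{nil}. The groups $\langle S_r(x)\rangle$ are nested, so the sets $z_r(x)$ together span a simplex of $\Delta$. Let $\tau(x)\in\Delta$ be the average over $r$ of the centers of the simplices $z_r(x)$. This is continuous for the same reason that $f$ was. Every vertex $c$ of the smallest simplex containing $\tau(x)$ satisfies
\begin{equation}\label{tau}
c\text{ commutes with }S_{\varepsilon/2}(x),\qquad d_c(x)\leq4^nm\varepsilon.
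\end{equation}

\medskip
\noindent\textbf{The map $\beta$.} Choose, $G$-equivariantly, a nonempty closed sublevel set $C_c$ of $d_{c^m}$ for each $c\in\A$. For a simplex $s$, the set $C_s=\bigcap_{c\in s}C_c$ is nonempty, as one sees by projecting to the $C_c$ one after another and using (P1). A point $w\in\Delta$ is a convex combination of the centers of a chain of simplices $s_0\subset\dots\subset s_q$, with weights $t_i>0$. Let $\beta(x,w)$ be the barycenter of the projections of $x$ to the $C_{s_i}$, with weights $t_i$. This defines $\beta:X\times\Delta\to X$ with the following properties.
\begin{itemize}
\item $\beta(x,w)\in C_c$ for every $c\in s_0$.
\item $\beta(\cdot,w)$ is $1$-Lipschitz and commutes with the centralizer of $\{c^m:c\in s_q\}$.
\end{itemize}

\subsection{The main proposition}
\begin{definition}
Let $G\leq\Gamma$ and $y\in X$. A point $x\in X$ is \emph{screened from $Gy$} if there is $\gamma\in\Gamma$ with $\gamma^m\in G$ and $d_\gamma(x)<\mu/2$ such that either
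\begin{itemize}
\item[(a)] $\gamma$ is parabolic and $m\,d_\gamma(x)<p(y)$, or
\item[(b)] $\gamma$ is wide, and $\Min(\gamma)$ contains $x$ and misses $Gy$.
\end{itemize}
\end{definition}

\begin{proposition}\label{key}
Let $C\subset X/G$ be a compact set containing the image of $y$. Suppose every point over the frontier of $C$ is screened from $Gy$. Then there are a bounded complex $K$ of $\F G$-modules and a class in $H^0(X/G;K)$ that vanishes on the complement of $C$ but not on $C$. In particular, $C$ cannot be homotoped off itself in $X/G$.
\end{proposition}

\subsubsection{\textbf{Proof of Theorem \ref{main} given Proposition \ref{key}}}
Take $G=\Gamma$, any $y\in X$, and $\delta<\min(\mu/2,\ell(y)/m)$. By Lemma \ref{cover}, every point over $M\setminus Q_\delta$ is screened from $\Gamma y$. Let $C$ be any compact set whose interior contains $Q_\delta$ and the image of $y$.\qed

\section{Proof of Theorem \ref{vanish}}\label{algebra}
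In this section $\Gamma$ and $\A$ are as in Theorem \ref{vanish}, and $V$ is an aspherical $n$-manifold without boundary with fundamental group $\Gamma$. A \emph{complex} means a bounded chain complex of $\F\Gamma$-modules. Poincar\'e duality gives $H^i_c(V;E)\cong H_{n-i}(\Gamma;E)$ for any complex $E$.

\subsection{Squaring}
\begin{lemma}\label{square}
Let $0\neq\xi\in H^i_c(V;E)$. If $H^j_c(V;E\otimes E)=0$ for all $j<2i$, then $\xi\cup\xi\neq0$. Consequently, if $H_d(\Gamma;E)\neq0$, then $H_j(\Gamma;E\otimes E)\neq0$ for some $j\geq2d-n$.
\end{lemma}
\begin{proof}
Let $D$ be the complex of compactly supported sections of a bounded $c$-soft resolution of $E$ on $V$. By the K\"unneth theorem \cite{Bredon}, $D\otimes D$ computes $H^*_c(V\times V;E\boxtimes E)$, compatibly with the action of $\Z/2$ that swaps the factors. If $z$ is a cocycle representing $\xi$, then the invariant cocycle $z\otimes z$ defines a Borel equivariant class $\Xi\in H^{2i}_{\Z/2,c}(V\times V;E\boxtimes E)$.

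Choose a functional $\lambda$ on $D^i$ that kills coboundaries and has $\lambda(z)=1$. Then $\lambda\otimes\lambda$ is an equivariant chain map, and it sends $\Xi$ to $1\in H^*(\Z/2)=\F[u]$. Hence $u^j\Xi\neq0$ for all $j$.

Off the diagonal the action is free, so there the equivariant compactly supported cohomology vanishes in large degrees. Restriction to the diagonal is therefore injective in large degrees. It follows that $\Xi$ restricts to a nonzero element of $H^{2i}_{\Z/2,c}(V;E\otimes E)$. Under the hypothesis, the Borel spectral sequence shows that this group injects into $H^{2i}_c(V;E\otimes E)$, where $\Xi$ becomes $\xi\cup\xi$. The last statement follows by duality.
\end{proof}

\subsection{Classes of abelian subgroups}
A \emph{class} will mean a commensurability class of finitely generated abelian subgroups of $\Gamma$. Classes are ordered by virtual inclusion. If $B_0$ represents $B$, we identify $B$ with the vector space $B_0\otimes\Q$, which has dimension at most $n$. The classes $A\leq B$ are then its subspaces. Let $\cP$ be the poset of classes whose representatives meet $\A$. Any class above an element of $\cP$ is in $\cP$.

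\begin{lemma}\label{quillen}
Sending a simplex to the class it generates gives a $\Gamma$-map $\Delta(\A)\to|\cP|$ that is a homotopy equivalence.
\end{lemma}
\begin{proof}
By Quillen's fiber lemma \cite{Quillen}, it suffices to show the following for a representative $B_0$ of an element of $\cP$: the full subcomplex on the vertices with a nonzero power in $B_0$ is contractible. It is nonempty. On any finite part of it, the map $a\mapsto a^j$ is contiguous to the inclusion, and for suitable $j$ it has image in a single simplex.
\end{proof}

So we may replace $K$ by the bounded complex $K(\cP)$. It has one generator of degree $q$ for each chain of $q\geq0$ elements of $\cP$.

For a module $J$ and a class $A$, let $J[A]$ be the set of vectors fixed by some representative of $A$. If $A\leq B$ then $J[B]\subset J[A]$, and $J[0]=J$. For a complex $E$, put
$$h(E)=\sup\{j:H_j(N;E)\neq0\text{ for some finitely generated abelian }N\leq\Gamma\},$$
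where $N=1$ is allowed.

\begin{lemma}\label{fixed}
Let $E$ be a complex of injective modules, and let $B_0$ represent a class $B$ of dimension $r$.
\begin{enumerate}
\item $H_j(E[B])=0$ for $j>h(E)-r$.
\item If $E$ is a resolution of the trivial module $\F$, then so is $E[B]$.
\item If $T_0\leq B_0$ represents $T$ and $A+T=B$, then $E[B]\subset E[A]$ induces an isomorphism on $H_*(T_0;-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Injective modules stay injective over subgroups. So $H_j(E[B])$ is the direct limit of the groups $H^{-j}(B_1;E)\cong H_{r+j}(B_1;E)$ over finite index subgroups $B_1\leq B_0$. This gives (1). It also gives (2), because restriction to the subgroup of squares kills $H^{>0}(B_1;\F)$.

For (3), let $J$ be injective and let $A_0\leq B_0$ represent $A$. In the Noetherian ring $\F B_0$, let $\mathfrak a_j$ be the ideal generated by the $a^j-1$ with $a\in A_0$. Since $\mathfrak a_{2j}\subset\mathfrak a_j^2$, the module $J[A]$ is the directed union over $j$ of the $\mathfrak a_j$-power torsion submodules of $J$. These are injective \cite[Lemma III.3.2]{Hartshorne}, and hence so is their union. Thus $J[A]$, and likewise $J[B]$, is injective over $B_0$ and so over $T_0$. They have the same $T_0$-invariants. So the inclusion is an isomorphism on $H^*(T_0;-)$, and by Poincar\'e duality for $T_0$ also on $H_*(T_0;-)$.
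\end{proof}

\subsection{The operation $W$}
Since $\Gamma$ has cohomological dimension at most $n$, every complex has a bounded injective resolution, unique up to homotopy. Replace $E$ by such a resolution, and let $WE$ be the total complex of
$$\cdots\to\bigoplus_{A_1<A_2}E[A_2]\to\bigoplus_{A_1}E[A_1]\to E.$$
The sums are over chains $\sigma$ in $\cP$. A chain with $q$ elements contributes $E[\sigma]:=E[\max\sigma]$, shifted up by $q$, where $\max\emptyset=0$. The differential deletes elements of the chain.\footnote{This is a derived version of the fixed point complexes of Ronan and Smith \cite{RS}.} By Lemma \ref{fixed}(2), $W\F\simeq K$.

\begin{lemma}\label{adjoint}
$H_*(\Gamma;WE\otimes F)\cong H_*(\Gamma;E\otimes WF)$ for all complexes $E$ and $F$.
\end{lemma}
\begin{proof}
Take $E$ and $F$ injective. Both tensor products contain the subcomplex $\bigoplus_\sigma E[\sigma]\otimes F[\sigma]$, and we show that both inclusions are isomorphisms on $H_*(\Gamma;-)$. Let $\Gamma_\sigma$ be the stabilizer of $\sigma$. By symmetry and Shapiro's lemma, it suffices to prove
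$$H_*(\Gamma_\sigma;I[\sigma]\otimes J/J[\sigma])=0$$
for injective modules $I$ and $J$.

The group $\Gamma_\sigma$ contains and commensurates the representatives $B_0$ of $B=\max\sigma$. Consider $\Gamma_\sigma$-modules in which every vector is fixed by some $B_0$. Such a module is a quotient of a sum of modules $\F[\Gamma_\sigma/B_0]$, and the kernel is again such a module. So $I[\sigma]$ has a resolution by these sums. Finally, $H_*(B_0;J/J[B])=0$ by Lemma \ref{fixed}(3) with $A=0$ and $T_0=B_0$.
\end{proof}

\subsection{$W$ does not raise degrees}
This is where the two hypotheses of Theorem \ref{vanish} are used.

\begin{proposition}\label{bounded}
$h(WE)\leq h(E)$ for every complex $E$.
\end{proposition}
\begin{proof}
Take $E$ injective, put $h=h(E)$, and fix a finitely generated abelian subgroup $N$. We also write $N$ for its class. We must show that $H_j(N;WE)=0$ for $j>h$.

\medskip
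\noindent\textbf{Step 1: A filtration.} For a class $A$, let $T(A)\leq N$ be the class of the group of elements of $N$ that centralize some representative of $A$. Suitable representatives of $A$ and $T(A)$ commute, so they generate a class $\widehat A=A+T(A)$. It satisfies $T(\widehat A)=T(A)=\widehat A\cap N$.

The number $\rho(A)=\dim A-\dim(A\cap N)$ is monotone in $A$. If $A'\leq A$ and $\rho(A')=\rho(A)$, then $A=A'+(A\cap N)$, and so $\widehat{A'}=\widehat A$. Filter $WE$ by $\rho(\max\sigma)$. The associated graded complex is then a direct sum of pieces $W_B$, indexed by the classes with $B=\widehat B$. With $T=B\cap N$, the piece $W_B$ consists of the chains for which $\max\sigma\leq B$ and $\max\sigma+T=B$.

Let $N_B$ be the stabilizer of $B$ in $N$. It suffices to show that $H_j(N_B;W_B)=0$ for $j>h$. If $B_0$ represents $B$, then $N\cap B_0$ fixes every chain in $W_B$. So by Lemma \ref{fixed}(3), we may replace each coefficient $E[\sigma]$ in $W_B$ by $E[B]$ without changing $H_*(N_B;W_B)$.

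\medskip
\noindent\textbf{Step 2: Shortening the chains.} Suppose first that $T=B$, so that $B=N$. If $N\notin\cP$, then $W_B=E$ and we are done by the definition of $h$. If $N\in\cP$, then the piece becomes $K(\cP_{\leq B})\otimes E[B]$, which is acyclic because $\cP_{\leq B}$ is a cone.

Now suppose $T\neq B$. Then $W_B=0$ unless $B\in\cP$. In that case the piece becomes
$$\big(K(\cP_{\leq B})/K(\cP')\big)\otimes E[B],\qquad\cP'=\{A\in\cP_{\leq B}:A+T\neq B\}.$$
The map $A\mapsto A+T$ deformation retracts $\cP'$ onto $\cQ=\{A\in\cP:T\leq A<B\}$. Since $K(\cP_{\leq B})$ is acyclic, the piece is equivalent over $N_B$ to $K(\cQ)\otimes E[B]$, shifted up by one. If $T\in\cP$, then $\cQ$ is a cone and we are done. So assume $T\notin\cP$.

\medskip
\noindent\textbf{Step 3: Removing unipotent stabilizers.} We adapt the Brown--Quillen argument for singular sets \cite{Quillen}. Call $u\in N_B$ \emph{unipotent} if it acts on the vector space $B$ by a unipotent map other than the identity. Suppose such elements exist. We claim that the union of their fixed subcomplexes in $|\cQ|$ is contractible. By the nerve lemma, it suffices to show that any finitely many of them, $u_1,\dots,u_l$, have contractible common fixed poset.

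Let $L=T+\sum_i(u_i-1)B$. Choose $v\in B$ with $(u_1-1)v\neq0$ and $(u_1-1)^2v=0$. After replacing $v$ by a multiple, $[u_1,v]$ is a nontrivial element of $\Gamma$ commuting with $u_1$ and $v$. It lies in $\A$, so $L\in\cP$.

Let $A$ be an invariant subspace with $T\leq A<B$. The $u_i$ are commuting unipotent maps of the nonzero space $B/A$, so $A+L\neq B$. Hence $L\in\cQ$, and $A\leq A+L\geq L$ contracts the fixed poset. This proves the claim.

So we may divide $K(\cQ)$ by the acyclic subcomplex spanned by the chains whose stabilizers contain a unipotent element. (If there are no unipotent elements, this subcomplex is zero.)

\medskip
\noindent\textbf{Step 4: Counting.} Let $r=\dim B$ and $t=\dim T$. A remaining chain is a flag
$$T<A_1<\dots<A_q<B,\qquad q\geq0,$$
whose stabilizer $N'$ in $N_B$ contains no unipotent element. We bound the rank of $N'$ as in Dirichlet's unit theorem. Triangularize the action of $N'$ on $B/T$ over $\mathbb C$, compatibly with the flag. The logarithms of the absolute values of the diagonal entries give a homomorphism $N'\to\R^{r-t}$.

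Since $\Gamma$ is integral, the characteristic polynomials have integer coefficients, so the image is discrete. The determinant on each of the $q+1$ successive quotients of the flag is a rational unit, hence $\pm1$. So the image has rank at most $r-t-(q+1)$.

By Kronecker's theorem, an element of the kernel has a power all of whose eigenvalues on $B$ equal $1$. This power acts trivially on $B$, so it lies virtually in $T(B)=T$. Thus the kernel has rank at most $t$, and
$$\rank N'\leq r-(q+1).$$
The chain sits in degree $q+1$. By Lemma \ref{fixed}(1), it contributes to $H_*(N_B;W_B)$ only in degrees at most $(q+1)+\rank N'+(h-r)\leq h$.
\end{proof}

\subsection{End of the proof}
Consider the operations $W$ and $E\mapsto\F[\Gamma/S]\otimes E$, for subgroups $S\leq\Gamma$. Each is self-adjoint in the sense of Lemma \ref{adjoint}. None increases $h$, by Proposition \ref{bounded} and Shapiro's lemma. Let $\mathcal E$ be the family of complexes $E=\Phi_1\cdots\Phi_l\F$, where the $\Phi_i$ are such operations, and let
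$$d=\sup\{j:H_j(\Gamma;E)\neq0\text{ for some }E\in\mathcal E\}.$$
Every $E\in\mathcal E$ has $h(E)\leq h(\F)\leq n$, so its own homology vanishes above degree $n$. Hence $d\leq2n$.

Choose $E=\Phi_1\cdots\Phi_l\F$ with $H_d(\Gamma;E)\neq0$. By self-adjointness,
$$H_*(\Gamma;E\otimes E)\cong H_*(\Gamma;\Phi_l\cdots\Phi_1E),$$
and $\Phi_l\cdots\Phi_1E\in\mathcal E$. So Lemma \ref{square} gives $d\geq2d-n$, that is, $d\leq n$. The theorem follows, because
\begin{align*}
H_*(S;K)&\cong H_*(\Gamma;\F[\Gamma/S]\otimes W\F),\\
H_*(S;K\otimes K)&\cong H_*(\Gamma;W(\F[\Gamma/S]\otimes W\F)).
\end{align*}
\qed

\section{Integrality of $\pi_1M$}
We return to $\Gamma=\pi_1M$. This section uses the curvature bounds but not the finiteness of the volume.

\begin{proposition}\label{integral}
$\Gamma$, and hence every subgroup of $\Gamma$, is integral.
\end{proposition}

Fix $t\in\Gamma$ commensurating a finitely generated abelian subgroup $A$. We first find points at which $t$ and many conjugates of $A$ have bounded displacement. The use of convex hulls and their boundaries follows \cite{CM}.

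\begin{lemma}\label{limit}
After replacing $A$ by a finite index subgroup, with basis $a_1,\dots,a_r$, there is a constant $D$ with the following property. For every $L$ there is a point of $X$ moved at most $D$ by $t$ and by all $t^ia_jt^{-i}$ with $0\leq i\leq L$.
\end{lemma}
\begin{proof}
Let $H=\langle A,t\rangle$. Consider proper CAT(0) spaces $Y$ of dimension at most $n$ and Alexandrov curvature at least $-1$, with an isometric $H$-action satisfying the following condition.
\begin{itemize}
\item[$(*)$] For all $y\in Y$, finite $F\subset H$ and $\eta>0$, there is $x\in X$ with $d_g(x)\leq d_g(y)+\eta$ for all $g\in F$.
\end{itemize}
This family contains $X$. It is closed under passing to invariant closed convex subsets, and to ultralimits along base points at which each element of $H$ has bounded displacement. Choose $Y$ in the family with an invariant splitting $Y=\R^k\times Z$, where $H$ acts on $\R^k$ by translations and $k$ is maximal.

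Then $H$ fixes no point of $\partial Z$. Otherwise, take an ultralimit along a ray to that point. The ray becomes a line, which $H$ carries to parallel lines with the same orientation. Its parallel set splits off one more factor $\R$ \cite[II.2.14]{BH}, contradicting maximality.

Next, every $a\in A$ is semisimple on $Z$, and hence on $Y$. Suppose $a$ is not. Let $Z_0$ be the closed convex hull of an $A$-orbit in $Z$. Changing the orbit, or replacing $A$ by a commensurable group, changes $Z_0$ by a finite Hausdorff distance. So $\partial Z_0$ is $H$-invariant. By (P1), the closed convex sets
$$Z_j=Z_0\cap\{d_a\leq\textstyle\inf_Zd_a+1/j\}$$
are nonempty. They are $A$-invariant, so each has boundary $\partial Z_0$, and their intersection is empty. Caprace and Lytchak \cite[Theorem 1.1, Proposition 2.1]{CL} showed that nested closed convex sets with empty intersection in a complete, finite dimensional CAT(0) space have a nonempty, finite dimensional common boundary of intrinsic radius at most $\pi/2$. Such a CAT(1) space has a point fixed by all its isometries \cite[Proposition 1.4]{BL}. So $H$ fixes a point of $\partial Z$, a contradiction.

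For $a\in A$, the dimension of $\Min(a^{j!})\subset Y$ is eventually constant. So by (P3) we may replace the basis elements $a_j$ by powers and assume that $\Min(a_j^l)=\Min(a_j)$ for all $l\neq0$. Then, by (P2), $P=\bigcap_j\Min(a_j)$ equals $\bigcap_{a\in A'}\Min(a)$ for every finite index subgroup $A'\leq A$. Hence $tP=P$. So for $y\in P$, the displacement of $t^ia_jt^{-i}$ at $y$ does not depend on $i$. Now apply $(*)$.
\end{proof}

The next lemma is a gap lemma of a familiar kind; compare \cite{KW}.

\begin{lemma}\label{gap}
For every $D$ there is $L_0$ such that, for every $x\in X$, the elements $g\in\Gamma$ with $d_g(x)\leq D$ normalize a finitely generated, virtually nilpotent subgroup $N$ and lie in at most $L_0$ cosets of it.
\end{lemma}
\begin{proof}
Choose an orthonormal frame $e_1,\dots,e_n$ at $x$. Put $\mathbf x=(x,\exp e_1,\dots,\exp e_n)\in X^{n+1}$ and $\|\gamma\|=d(\mathbf x,\gamma\mathbf x)$. By Rauch comparison, when $\|\gamma\|\leq1$, both $d_\gamma(x)$ and the difference at $x$ between $d\gamma$ and parallel transport are bounded by a constant times $\|\gamma\|$. So there is $\kappa=\kappa(n,D)>1$ such that $\|g\gamma g^{-1}\|\leq\kappa\|\gamma\|$ whenever $\|\gamma\|\leq1$ and $d_g(x)\leq D$.

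Let $\Gamma_s=\langle\gamma:\|\gamma\|\leq s\rangle$. For $s\leq\mu$ these groups take at most $\nu=\nu(n)$ values, by Gromov's short basis argument \cite{Gflat}. Indeed, choose $\gamma_1,\gamma_2,\dots$ successively, each of least norm outside the group generated by its predecessors. Then $d(\gamma_i\mathbf x,\gamma_j\mathbf x)\geq\max(\|\gamma_i\|,\|\gamma_j\|)$. As long as the norms are at most $1$, Toponogov's theorem separates the directions from $\mathbf x$ to the $\gamma_i\mathbf x$ by a definite angle.

So $\Gamma_s=\Gamma_{\kappa s}$ for some $s\in[\mu\kappa^{-\nu},\mu\kappa^{-1}]$. Let $N=\Gamma_s$. It is finitely generated, virtually nilpotent by the Margulis lemma, and normalized by all $g$ with $d_g(x)\leq D$. For these $g$, the points $g\mathbf x$ lie in a ball of radius $(n+1)(D+2)$, and points from different cosets are more than $s$ apart. Volume comparison bounds the number of cosets in terms of $n$ and $D$.
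\end{proof}

\begin{proof}[Proof of Proposition \ref{integral}]
Take $D$ from Lemma \ref{limit} and $L_0$ from Lemma \ref{gap}. Apply Lemma \ref{gap} at the point that Lemma \ref{limit} gives for $L=L_0^r$. By the pigeonhole principle, two of the tuples $(t^ia_jt^{-i})_j$ agree modulo $N$. So some $t^l$ with $l\geq1$ commutes with $A$ modulo $N$. Then $\Pi=\langle N,A,t^l\rangle$ is virtually polycyclic, so it embeds in some $GL_d(\Z)$ by the Auslander--Swan theorem \cite{Segal}.

The identity component of the Zariski closure of $A$ is abelian and depends only on the commensurability class of $A$. Its intersection with $\Pi$ is therefore a finitely generated abelian group that is normalized by $t^l$ and virtually contains $A$. So the eigenvalues of $t^l$ on $A\otimes\Q$ are algebraic integers, and hence so are those of $t$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}
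Let $V=X/G$, let $\bar y\in V$ be the image of $y$, and let
$$\A=\{a\in G:\Min(a^j)\cap Gy=\emptyset\text{ for all }j\neq0\}.$$
This set is closed under conjugation and nonzero powers, and it contains the parabolic elements of $G$. So it is admissible by Lemma \ref{nil}. Let $\Delta=\Delta(\A)$ and $K=K(\Delta)$. We take $K$ to be bounded, using Lemma \ref{quillen}.

\subsection{Pushing away from $Gy$}
For $a\in\A$, put $\theta(a)=\min_{g\in G}d_a(gy)$. The minimum exists because $\Gamma$ is discrete, so $\theta(a)>|a|$. Construct $\tau$ and $\beta$ as in Subsection \ref{push}, with $\varepsilon=\mu$ and
$$C_c=\{d_{c^m}\leq(|c^m|+\theta(c^m))/2\}.$$
Then $\beta$ takes values in $X\setminus Gy$.

Let $U$ be the set of $x\in X$ for which some $a\in S_{\mu/2}(x)$ has $d_a(x)<\theta(a)$. It is open and $G$-invariant, misses $Gy$, and contains every screened point. For such $x$ and $a$, the map $\beta(\cdot,\tau(x))$ commutes with $a$ by (\ref{tau}). By (P1), $d_a<\theta(a)$ on the segment from $x$ to $\beta(x,\tau(x))$. Therefore
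\begin{equation}\label{homotopy}
\beta\circ(\mathrm{id},\tau):U\to X\setminus Gy\ \text{ is equivariantly homotopic to the inclusion.}
\end{equation}

\subsection{The class}
The set $C_0=C\setminus(U/G)$ is compact, contains $\bar y$, and lies in the interior of $C$. Let $O\subset X$ be the preimage of that interior. The map $\tau:O\cap U\to\Delta$ and the augmentation of $C_*(O)$ give a map of mapping cones. This is a morphism $C_*(O,O\cap U)\to K$ in the derived category of $\F G$-modules, that is, a class
$$\xi\in H^0(O/G,(O\cap U)/G;K)\cong H^0(V,V\setminus C_0;K).$$

The map $\beta$ gives a morphism
$$K\simeq K(X\times\Delta)\to K(X\setminus Gy)\simeq C_*(X,X\setminus Gy).$$
By (\ref{homotopy}), its composition with $\xi$ is induced by the inclusion of pairs. Compose further with the generator of $H^n(V,V\setminus\bar y;\F)$, viewed as a morphism from $C_*(X,X\setminus Gy)$ to a shift of $\F$. We get a change of coefficients $H^0_c(V;K)\to H^n_c(V;\F)$ that takes $\xi$ to the class dual to a point. So $\xi\neq0$ in $H^0_c(V;K)$.

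\subsection{Its square}
By Proposition \ref{integral}, Theorem \ref{vanish} applies to $G$. It gives $H^j_c(V;K\otimes K)=0$ for $j<0$. So $\xi\cup\xi\neq0$ by Lemma \ref{square}.

Let $\bar\xi\in H^0(V;K)$ be the image of $\xi$. It vanishes on $V\setminus C$. By excision, the product $\xi\cup\xi=\xi\cup\bar\xi$ depends only on $\xi$ and the restriction of $\bar\xi$ to the interior of $C$. So $\bar\xi$ does not vanish on $C$. A homotopy of $C$ into its complement would make it vanish there.\qed

\section{Proof of Theorem \ref{tame}}
The implication $(1)\Rightarrow(2)$ is clear, and $(3)\Rightarrow(1)$ is the Gromov--Schroeder theorem. The next two lemmas give $(2)\Rightarrow(3)$.

\subsection{The ends are parabolic}
\begin{lemma}
If $\Gamma$ is of type $FP$ over $\F$, then $p\to0$ at infinity in $M$.
\end{lemma}
\begin{proof}
Suppose not. For $x\in X$, let $Z(x)$ be the finite set of wide $\gamma$ with $x\in\Min(\gamma)$ and $|\gamma|<\mu/2$. Let $A(x)=\langle\gamma^m:\gamma\in Z(x)\rangle$, which is central in $N(x)$ by Lemma \ref{nil}.

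For small $\eta>0$, the set $\{p>\eta\}\subset M$ is unbounded. Let $\rho(\eta)$ be the lower limit of $\rank A(x)$ as $x$ goes to infinity in this set. This integer can only drop as $\eta$ decreases. So we can fix $\eta<\mu/2$ with $\rho(\eta)=\rho(\eta/2m)=:\rho$.

Choose a compact set $Q\subset M$, with preimage $\widetilde Q\subset X$, so large that
\begin{itemize}
\item[(i)] $\rank A(x)\geq\rho$ whenever $x\notin\widetilde Q$ and $p(x)>\eta/2m$, and
\item[(ii)] $C_*(\widetilde Q)\to C_*(X)$ has an equivariant right inverse up to chain homotopy.
\end{itemize}
Condition (ii) can be met because $C_*(X)$ is equivariantly chain homotopy equivalent to a finitely generated complex.

By Lemma \ref{cover}, there is a point $y$ with $p(y)>\eta$ and $\rank A(y)=\rho$ such that some element of $Z(y)$ has translation length less than $\min_Q\ell$. Let $G$ be the centralizer of $A(y)$, and let
$$P=\bigcap_{\gamma\in Z(y)}\Min(\gamma)=\bigcap_{\gamma\in Z(y)}\Min(\gamma^m).$$
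Then $P$ is $G$-invariant and misses $\widetilde Q$. For $x\in P$ we have $A(y)\leq A(x)$, so $N(x)\leq G$. The map $P/G\to M$ is proper, because only finitely many conjugates of the elements of $Z(y)$ move some point of a given compact set less than $\mu/2$.

We claim that every frontier point $x$ of $P$ is screened from $Gy$. If $p(x)\leq\eta/2m$, then (a) holds. Otherwise, choose $x'\notin P$ so close to $x$ that $Z(x')\subset Z(x)$ and (i) applies to $x'$. Suppose $Z(x')\subset Z(y)$. Then $A(x')$ has finite index in $A(y)$, so each $\gamma\in Z(y)$ has a nonzero power in $A(x')$. By (P2) and wideness this gives $x'\in P$, which is false. So there is $\gamma\in Z(x)\setminus Z(y)$.

If $gy\in\Min(\gamma)$ for some $g\in G$, then $g^{-1}\gamma^mg$ lies in $A(y)$. It therefore commutes with $g$ and equals $\gamma^m$. Then $y\in\Min(\gamma^m)=\Min(\gamma)$, contradicting $\gamma\notin Z(y)$. So (b) holds, and the claim follows.

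Take $\delta<\min(\mu/2,\ell(y)/m)$. By Lemma \ref{cover}, the points of $P$ over $M\setminus Q_\delta$ are also screened from $Gy$. So Proposition \ref{key} applies to the part $C$ of $P/G$ lying over a large compact subset of $M$. It gives a nonzero class in $H^0(X/G;K)$ that vanishes off $C$, and hence on $\widetilde Q/G$. But (ii) says that restriction to $\widetilde Q/G$ is injective. This is a contradiction.
\end{proof}

\subsection{Parabolic ends have no arbitrarily short closed geodesics}
\begin{lemma}
If $p\to0$ at infinity in $M$, then the translation lengths of the hyperbolic elements of $\Gamma$ are bounded away from zero.
\end{lemma}
\begin{proof}
Fix $y\in M$, and fix $\varepsilon>0$ with $m\varepsilon<\ell(y)$ and $4^nm\varepsilon\leq\mu$. Apply Subsection \ref{push} with $G=\Gamma$ and $\A$ the set of all parabolic elements. For $t\geq1$, let $\beta_t$ be the map given by the sets $C_c=\{d_{c^m}\leq|c^m|+1/t\}$. Since $c$ is parabolic and $\Gamma$ is discrete, the image of $C_c$ in $M$ leaves every compact set as $t\to\infty$.

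Let $M_0\subset M$ be a compact codimension zero submanifold with $y$ in its interior and $p<\varepsilon/2$ on its boundary. Extend its inclusion to a map
$$M_0\cup(\partial M_0\times[0,\infty))\to M$$
as follows. Working in $X$, first move a boundary point $x$ along the geodesic to $\beta_1(x,\tau(x))$, and then follow $t\mapsto\beta_t(x,\tau(x))$. Only finitely many conjugacy classes of vertices $c$ occur, so this map is proper. By (\ref{tau}) and (P1), $\ell\leq m\varepsilon$ on the image of the collar, so $y$ is covered exactly once. Thus the map has degree one mod $2$ and is onto.

Suppose there are hyperbolic $a_j$ with $|a_j|\to0$. After conjugating them, we get for large $j$ points
$$z_j=\beta_{t_j}(x_j,\tau(x_j))\in\Min(a_j),$$
with the $x_j$ in a compact subset of $X$. Passing to a subsequence, assume that the $\tau(x_j)$ lie in the interior of a single simplex $s$. Let $H$ be the centralizer of $\{c^m:c\in s\}$. The maps $\pi_j=\beta_{t_j}(\cdot,\tau(x_j))$ are $1$-Lipschitz and commute with $H$. For $c\in s$ we have $d_c(z_j)\leq d_c(x_j)\leq\mu$. So $a_j^m\in H$ for large $j$, by Lemma \ref{nil} applied to $N(z_j)$.

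Since $O(n)$ is compact, there are positive powers $b_j$ of $a_j^m$ whose translation lengths tend to $0$ and whose holonomies at $z_j$ tend to the identity. By Rauch comparison, $d_{b_j}\to0$ uniformly on balls of any fixed radius about $z_j$.

Pick any $y_0\in X$. Given $y_{i-1}$, the distance from $\pi_j(y_{i-1})$ to $z_j=\pi_j(x_j)$ is bounded independently of $j$. So we can choose $j_i>j_{i-1}$ such that $b_{j_i}$ moves $y_i:=\pi_{j_i}(y_{i-1})$ at most $\mu$. By (P1), all of $b_{j_1},\dots,b_{j_i}$ then move $y_i$ at most $\mu$. By Lemma \ref{nil}, the hyperbolic elements $e_i=b_{j_i}^m$ all commute, and $|e_i|\to0$.

Let $P_i=\bigcap_{l\leq i}\Min(e_l)$. Choose $i$ beyond which $\dim P_i$ and the rank of $\langle e_1,\dots,e_i\rangle$ are constant. For $l>i$, a nonzero power of $e_l$ lies in $\langle e_1,\dots,e_i\rangle$, so (P2) and (P3) give $P_i\subset\Min(e_l)$. Thus the $e_l$ move a fixed point of $P_i$ by arbitrarily small positive amounts. This contradicts the discreteness of $\Gamma$.
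\end{proof}

\section{Miscellaneous}

\subsection{Products with a line}
Every compact subset of a product $N\times\R$ can be translated off itself. So by Theorem \ref{main}, no manifold homeomorphic to $N\times\R$, with $N$ compact or not, has a complete, finite volume metric with $-1\leq\sec\leq0$.

\subsection{The fundamental group determines the dimension}
The class of Section \ref{proofkey}, for $G=\Gamma$, shows that $H_n(\Gamma;K)\neq0$. The complex $K$ depends only on an admissible subset of $\Gamma$, and Theorem \ref{vanish} applies to any aspherical manifold with fundamental group $\Gamma$. So every such manifold has dimension at least $n$. For locally symmetric $M$ this is due to Bestvina and Feighn \cite{BF}.

\subsection{The hypotheses of Theorem \ref{vanish}}
The condition on commutators cannot be dropped. Let $\Gamma$ be the integral Heisenberg group, so $n=3$, and let $\A$ be its set of noncentral elements. Then $\Delta(\A)$ has infinitely many components, each contractible and $\Gamma$-invariant, so $H_4(\Gamma;K)\neq0$. We do not know whether integrality is necessary. It was used only in Step 4 of Proposition \ref{bounded}.

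\end{document}
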